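\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\ro}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\maj}{\mathrm{maj}}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}

\begin{document}

\title[A mixed-norm multifractal formalism]{Dilations on a Gibbs weighted tree, multiple ergodic averages, and a mixed-norm multifractal formalism}
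\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coupling generation $n$ of a Gibbs weighted tree to generation $\ro n$ is known to destroy the multifractal formalism. We restore the formalism by replacing the partition function with a mixed norm whose exponent depends on the generation. The resulting Legendre spectrum bounds the singularity spectrum of every positive capacity, and it is exact for all capacities built from a continuous potential and finitely many dilations. We also obtain the Hausdorff and packing dimensions of the level sets of the multiple ergodic averages $\frac1n\sum_{k<n}F(T^kx,T^{2k}x,\dots,T^{\ell k}x)$ on a full shift, for every continuous $F$. This solves a problem of Fan, Liao and Ma. Finally, we prove the large deviation principle for these averages under Gibbs measures, and we show that a potential depending on four letters can produce a first order phase transition.
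\end{abstract}

\maketitle

\section{Introduction}

The multifractal formalism predicts the size of the level sets of a capacity from a partition function which is computed one generation at a time. This article determines what replaces that prediction when distant generations are coupled by dilations.

We first fix the setting. We write $\log$ for the logarithm in base $2$, $\ln$ for the natural one, and $\dim$, $\dim_P$ for the Hausdorff and packing dimensions, with $\dim\emptyset=\dim_P\emptyset=-\infty$. Let $\A$ be a finite alphabet and $d=\log\#\A>0$. The space $\Sigma$ of sequences $x=(x_k)_{k\ge0}$ over $\A$ carries the shift $T$ and the distance $2^{-|x\wedge y|}$. The prefix of length $n$ of $x$ is $x_{<n}$, and $[x_{<n}]$ is its cylinder. When $\A=\{0,1\}^d$, this prefix codes a closed dyadic cube $I_n(x)\subset[0,1]^d$, and every subset of $[0,1]^d$ has the same dimension as its preimage in $\Sigma$.

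A capacity is a non-decreasing map $\mu$ from the Borel subsets of $[0,1]^d$ to $\R_+$. All our capacities are positive on dyadic cubes. Let $3I$ be the union of $I$ and its neighbors. The singularity spectrum and the $L^q$-spectrum of $\mu$ are
$$
\sigma_\mu(H)=\dim\Big\{x:\ \liminf_{n}\frac{\log\mu(3I_n(x))}{-n}=H\Big\},\qquad
\tau_\mu(q)=\liminf_n\frac{-1}{n}\log\sum_{I\text{ of generation }n}\mu(3I)^q .
$$
One always has $\sigma_\mu(H)\le\tau_\mu^*(H):=\inf_q(qH-\tau_\mu(q))$ \cite{BMP,LVV}, and the multifractal formalism is said to hold in case of equality. It holds for Gibbs capacities, that is, for powers of Gibbs measures.

Barral and Seuret studied two operations on a Gibbs capacity. The first, a random sparse sampling, preserves the formalism \cite{BS20}. The second is the dilation $D_\ro$, $0<\ro<1$, which gives to a cube of generation $n$ the mass of its ancestor of generation $\lf\ro n\rf$. They showed in \cite{BS} that it breaks the formalism, alone or followed by a sufficiently dense sampling, and they observed that Olsen's formalism \cite{Olsen} is no remedy for their model. Related failures appear in \cite{EV}. These spectra were computed by arguments specific to each model. To look for a general rule, we allow an arbitrary continuous coupling between finitely many dilated generations.

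\begin{definition}\label{def:int}
Let $\ro_1,\dots,\ro_\ell$ be positive reals. The vector $\delta(k)=(\lf\ro_i(k+1)\rf-\lf\ro_ik\rf)_{i\le\ell}$ takes finitely many values. For each value $\delta$, let $F_\delta:\Sigma^\ell\to\R^D$ be continuous. The sequence $f=(f_k)_{k\ge0}$ given by
$$
f_k(x)=F_{\delta(k)}\big(T^{\lf\ro_1k\rf}x,\dots,T^{\lf\ro_\ell k\rf}x\big)
$$
is called an \emph{interaction}. It is \emph{scalar} if $D=1$. We set
$$
S_nf=\sum_{k<n}f_k,\qquad E_f(\alpha)=\Big\{x\in\Sigma:\ \lim_n\frac{S_nf(x)}n=\alpha\Big\}.
$$
A capacity $\mu$ is a \emph{dilated Gibbs capacity} if $-\log\mu(3I_n(x))=S_n\psi(x)+o(n)$, uniformly in $x$, for some scalar interaction $\psi$.
\end{definition}

If $\mu$ is one of the Gibbs capacities of \cite{BS}, then $D_\ro\mu$ is of this type, with $\psi_k=\delta(k)\,\chi\circ T^{\lf\ro k\rf}$ for a H\"older function $\chi$. Products and positive powers of dilated Gibbs capacities are again of this type. So is the capacity $E\mapsto\sup_{I\subset E}c_I$, where $c_I=\max_I2^{-S_n\psi}$ for $I$ of generation $n$, whenever all $\ro_i\le1$ and $\psi$ comes from a positive continuous function on $(\R^d/\Z^d)^\ell$.

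For $\ro_i=i$ the vector $\delta(k)$ is constant, and $S_nf/n$ is the multiple ergodic average
\begin{equation}\label{eq:mea}
\frac1n\sum_{k<n}F(T^kx,T^{2k}x,\dots,T^{\ell k}x).
\end{equation}
When $\ell=1$, the dimension of $E_f(\alpha)$ is the Legendre transform of the pressure \cite{FFW}. The problem of computing it for $\ell\ge2$ was posed by Fan, Liao and Ma \cite{FLM}; see also Kifer \cite{Kifer} and the survey \cite{Fan}. They solved it for products of signs. After the work of Kenyon, Peres and Solomyak on multiplicative subshifts \cite{KPS}, the averages of $x_kx_{2k}$ were treated by Peres and Solomyak \cite{PS}. Fan, Schmeling and Wu \cite{FSW} then treated all averages of the form $\varphi(x_k,x_{mk},\dots,x_{m^{\ell-1}k})$. Non-constant Lyapunov exponents were considered in \cite{LR}, and subshifts defined by the semigroup generated by $2$ and $3$ in \cite{PSSS}.

In these works the indices split into classes which do not interact, such as the chains $\{i,2i,4i,\dots\}$ with $i$ odd. There is no such splitting once $F$ involves two consecutive letters, as in $x_kx_{k+1}x_{2k}$, and to our knowledge the general problem has remained open. The same obstacle appears for large deviations. For \eqref{eq:mea} with $\ell\ge2$, the results of Kifer and Varadhan \cite{KV} concern independent letters and functions of the first letters; see also \cite{CCGR}.

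We treat all interactions, and prove the following.
\begin{itemize}
\item The Hausdorff spectrum $\alpha\mapsto\dim E_f(\alpha)$ is the Legendre transform of a new pressure, in which the $k$-th letter is summed in the $\ell^k$ norm. The packing spectrum is also given by a Legendre formula (Theorem~\ref{th:limit}).
\item Mixed norms define a multifractal formalism which is always at least as sharp as the classical one (Proposition~\ref{prop:upper}). It holds at every exponent for every dilated Gibbs capacity (Theorem~\ref{th:sing}).
\item The averages $S_nf/n$ obey a large deviation principle under every Gibbs measure (Theorem~\ref{th:ldp}).
\item First order phase transitions occur for locally constant potentials (Theorem~\ref{th:toom}), in contrast with the analyticity found in \cite{FSW}.
\end{itemize}

\section{Statement of the main results}

\subsection{Mixed norms, and the level sets of multiple averages}

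Let $\mathbf w=(w_0,\dots,w_{N-1})$ be positive numbers and let $G:\Sigma\to(0,\infty)$ be continuous. Define
$$
G_N(x_{<N})=\max_{[x_{<N}]}G,\qquad G_k(x_{<k})=\Big(\sum_{c\in\A}G_{k+1}(x_{<k}c)^{1/w_k}\Big)^{w_k}\quad(0\le k<N),
$$
and set $\|G\|_{\mathbf w}=G_0$. When all $w_k$ equal $1$, this is the usual partition function.

We use two kinds of weights. The \emph{harmonic} weight is $\mathbf h_N=(1,\frac12,\dots,\frac1N)$. Next, let $\W$ be the convex hull of the functions $t^{-1}\one_{[0,t)}$, $t>0$. It consists of non-increasing step functions with integral $1$. For $w\in\W$, let $w[n]$ be the list of the non-zero numbers $w(k/n)$, $k\ge0$. Finally, let $\mathcal V$ be the space of right-continuous step functions $v:[0,\infty)\to\R^D$ with bounded support.

\begin{theorem}\label{th:limit}
Let $f$ be an interaction with values in $\R^D$.
\begin{enumerate}
\item For every scalar interaction $\phi$, and all $v\in\mathcal V$, $w\in\W$, the following limits exist:
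$$
P(\phi)=\lim_{N\to\infty}\frac1{\ln N}\log\Big\|2^{\sum_{k<N}\frac{\phi_k}{k+1}}\Big\|_{\mathbf h_N},\qquad
\Psi_f(v,w)=\lim_{n\to\infty}\frac1n\log\Big\|2^{\sum_k\langle v(k/n),f_k\rangle}\Big\|_{w[n]}.
$$
\item For every $\alpha\in\R^D$,
$$
\dim E_f(\alpha)=\inf_{q\in\R^D}\big(P(\langle q,f\rangle)-\langle q,\alpha\rangle\big).
$$
\item For every $\alpha\in\R^D$,
$$
\dim_PE_f(\alpha)=\inf_{v\in\mathcal V}\Big(\Psi_f(v,\one_{[0,1)})-\int\langle v(t),\alpha\rangle\,dt\Big).
$$
\end{enumerate}
In particular, $E_f(\alpha)$ is empty exactly when these infima equal $-\infty$.
\end{theorem}

We call $P$ the \emph{harmonic pressure}. For $\phi_k=\varphi(x_k)$ the norm factorizes, and $P(\phi)=\log\sum_c2^{\varphi(c)}$ is the usual pressure. For $\phi_k=\varphi(x_k,x_{2k})$ it factorizes over chains, and one recognizes the nonlinear recursion of \cite{KPS,FSW}. A closed form should not be expected in general, since the dilations $1,2,3$ already produce planar lattice models. Non-constant Lyapunov exponents are covered by Remark~\ref{rem:conformal}.

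\subsection{The singularity spectrum}

Let $U=(U_n)_{n\ge1}$ be continuous functions on $\Sigma$ such that $U_n\ge-Cn$ for some constant $C$. For a capacity, one takes $U_n(x)=-\log\mu(3I_n(x))$. Set $\underline E_U(H)=\{x:\liminf_nU_n(x)/n=H\}$ and
$$
\tau_U(q,w)=\liminf_{n\to\infty}\frac{-1}n\log\big\|2^{-qU_n}\big\|_{w[n]},\qquad
\tau_U^\flat(q)=\liminf_{N\to\infty}\frac{-1}{\ln N}\log\Big\|2^{-q\sum_{n\le N}U_n/n^2}\Big\|_{\mathbf h_N}.
$$
The classical $L^q$-spectrum is $\tau_U(q)=\tau_U(q,\one_{[0,1)})$.

\begin{definition}
The \emph{mixed Legendre spectrum} of $U$ is $\Lambda_U=\min(\Lambda_U^+,\Lambda_U^-)$, where
$$
\Lambda_U^+(H)=\inf_{q\ge0,\ w\in\W}\big(qH-\tau_U(q,w)\big),\qquad
\Lambda_U^-(H)=\inf_{q\le0}\big(qH-\tau_U^\flat(q)\big).
$$
\end{definition}

\begin{proposition}\label{prop:upper}
For every such $U$ one has $\tau_U^\flat\ge\tau_U$, and $\dim\underline E_U(H)\le\Lambda_U(H)\le\tau_U^*(H)$ for all $H\in\R$.
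\end{proposition}

\begin{theorem}\label{th:sing}
Let $\psi$ be a scalar interaction and suppose that $U_n=S_n\psi+o(n)$ uniformly. Then the lower limits defining $\tau_U$ and $\tau_U^\flat$ are limits, and $\tau_U^\flat(q)=-P(-q\psi)$. The mean of $S_n\psi/n$ under the uniform measure has a limit $H_0$, and for every $H\in\R$
$$
\dim\underline E_U(H)=\Lambda_U(H)=\begin{cases}\Lambda_U^+(H)&\text{if }H\le H_0,\\ \Lambda_U^-(H)&\text{if }H\ge H_0.\end{cases}
$$
In particular, every dilated Gibbs capacity obeys the mixed-norm formalism at every exponent.
\end{theorem}

Thus, in the increasing part of the spectrum, one must minimize over a whole temperature profile $w$, as in the Parisi formula for spin glasses \cite{Tal}. For $D_\ro\mu$ the profile $w=\ro^{-1}\one_{[0,\ro)}$ gives $\tau_U(q,w)=\tau_\mu(\ro q)$, which leads to the correct spectrum $\sigma_\mu(\cdot/\ro)$.

\begin{example}
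Let $\A=\{-1,1\}$ and $\psi_k=2x_k-3x_{\lf k/2\rf}$. Let $\mathsf h(m)$ be the entropy of the law on $\A$ with mean $m$. All the norms factorize. One finds $P(q\psi)=\log(2^q+2^{-q})$, so $\dim E_\psi(H)=\mathsf h(H)$ on $[-1,1]$. Moreover $S_n\psi/n=m_2-2m_1+o(1)$, where $m_1$ and $m_2$ are the means of the two halves of $x_{<n}$. For $-3\le H\le0$ one gets $\dim\underline E_U(H)=\mathsf h(H/3)$, the optimal choices being $m_2=-m_1=H/3$ and $w=\frac43\one_{[0,1/2)}+\frac23\one_{[1/2,1)}$. The classical spectrum is $\tau_U^*(H)=\max\{\frac12(\mathsf h(m_1)+\mathsf h(m_2)):m_2-2m_1=H\}$. Hence $\dim E_\psi(H)<\dim\underline E_U(H)<\tau_U^*(H)$ for $-3<H<0$.
\end{example}

\begin{remark}
The sampled capacities $\mathsf M_{\ro,\eta}(\mu)$ of \cite{BS}, $0<\ro<1$, are not covered by Theorem~\ref{th:sing}. Still, almost surely they dominate $2^{-o(n)}D_\ro\mu$ at generation $n$, and their spectrum is $\sigma_\mu(H/\ro)$ for $H\ge\ro\tau_\mu'(0)$ \cite[Section 5.3 and Theorem 2.4]{BS}. So their function $\Lambda^-$ is at most that of $D_\ro\mu$. By Proposition~\ref{prop:upper} and Theorem~\ref{th:sing}, they obey the mixed-norm formalism on the whole decreasing part of the spectrum, where the classical formalism fails. We make no such claim for their increasing part.
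\end{remark}

\subsection{Large deviations and phase transitions}

\begin{theorem}\label{th:ldp}
Let $\mathsf m$ be a probability measure on $\Sigma$ such that $\log\mathsf m[x_{<n}]=\sum_{k<n}\varphi(T^kx)+o(n)$ uniformly, for some continuous $\varphi$. For every interaction $f$, the law of $S_nf/n$ under $\mathsf m$ satisfies the large deviation principle with speed $n$ and a convex good rate function.
\end{theorem}

This applies to Gibbs measures of H\"older potentials, and in particular to Markov chains with positive transition probabilities.

For the last result, let $\A=\{-,+\}$ and let $\mathsf p$ be the transition matrix with $\mathsf p(-|+)=\ep$ and $\mathsf p(+|-)=\ep/2$. Writing $\maj$ for the majority, set
\begin{equation}\label{eq:toom}
\psi_k(x)=-\log\mathsf p\big(x_k\,\big|\,\maj(x_{\lf k/2\rf},x_{\lf k/3\rf},x_{\lf k/5\rf})\big),\qquad U_n=S_n\psi .
\end{equation}

\begin{theorem}\label{th:toom}
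If $\ep>0$ is small enough, neither $\tau_U$ nor $\tau_U^\flat$ is differentiable at $q=1$. Moreover, $\dim E_\psi(H)=\dim\underline E_U(H)=H$ for all $H$ in a non-trivial interval.
\end{theorem}

\subsection{Method and organisation of the article}

To a measure on $\Sigma$ we attach a profile, which records the entropy of each letter and the mean of each $f_k$. The central result, Theorem~\ref{th:real}, says that any profile which is asymptotically possible \emph{on average} can be followed \emph{almost surely}, at all scales. The dimension formulas then reduce to convex duality.

Several ingredients have precedents. Nested sums with varying exponents go back to McMullen \cite{McM}, and they appear in the weighted thermodynamic formalism \cite{BF} and in \cite{KPS,FSW}. Averaging over scales to bound a dimension is used in \cite{McM,KPS,DS}. Our profiles play the role of the templates of \cite{DFSU}. The proof of Theorem~\ref{th:real} uses F\o lner sets in the spirit of \cite{OW}, superposed as in Matheron's dead leaves model \cite{BGR}. Theorem~\ref{th:toom} transplants the link between Toom's automaton and phase coexistence \cite{Toom,LMS}.

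Section~\ref{sec:prof} introduces the profiles. Theorem~\ref{th:real} is proved in Section~\ref{sec:real}, and the results above are deduced from it in Section~\ref{sec:proofs}.

\section{More on mixed norms, and entropy profiles}\label{sec:prof}

\subsection{Two identities}
We write $\Ent_\nu$ for Shannon entropy under a probability measure $\nu$ on $\Sigma$.

\begin{lemma}\label{lem:var}
For every continuous $V:\Sigma\to\R$,
$$
\log\|2^V\|_{\mathbf w}=\max_\nu\Big(\sum_{k<N}w_k\,\Ent_\nu(x_k|x_{<k})+\int V\,d\nu\Big).
$$
\end{lemma}

\begin{proof}
For $w>0$ and reals $(y_c)_{c\in\A}$, the number $w\log\sum_c2^{y_c/w}$ is the maximum of $w\,\Ent(p)+\sum_cp_cy_c$ over probability vectors $p$. Applying this to the law of $x_k$ given $x_{<k}$, for $k=N-1,\dots,0$, gives the inequality $\ge$. Equality holds when these conditional laws are optimal and, in each cylinder of length $N$, $\nu$ sits at a maximum of $V$.
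\end{proof}

Since $\sum_{k<n\le N}n^{-2}=\frac1{k+1}+O((k+1)^{-2}+N^{-1})$, every bounded sequence $(y_k)$ satisfies
\begin{equation}\label{eq:abel}
\sum_{k<N}\frac{y_k}{k+1}=\sum_{n\le N}\frac1{n^2}\sum_{k<n}y_k+O(\sup_k|y_k|).
\end{equation}

\subsection{Profiles}
Fix an interaction $f$ and set $\|f\|=\sup_k\|f_k\|_\infty$. A \emph{profile} is a measurable map $g=(h,a):(0,\infty)\to[0,d]\times\R^D$ with $|a|\le\|f\|$, defined up to null sets. With the distance
$$
\dist(g,g')=\sup_{t>0}\frac1{(1+t)^{2}}\Big|\int_0^t(g-g')\Big|,
$$
the profiles form a compact convex set, by the Arzel\`a--Ascoli theorem. For $\lambda>0$ put $g^\lambda(t)=g(\lambda t)$. The profile of a probability measure $\nu$ is
$$
g_\nu(t)=\Big(\Ent_\nu(x_k|x_{<k}),\ \int f_k\,d\nu\Big)\qquad\text{for }k\le t<k+1 .
$$

\begin{definition}
Let $\K$ be the closed convex hull of the set of all limits $\lim_ng_{\nu_n}^{\lambda_n}$, where the $\nu_n$ are probability measures and $\lambda_n\to\infty$. Let $\C\subset\R\times\R^D$ be the set of constant profiles in $\K$.
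\end{definition}

Both sets are compact and convex, and $\K$ is invariant under the maps $g\mapsto g^\lambda$. By compactness,
\begin{equation}\label{eq:near}
\sup_\nu\dist(g_\nu^\lambda,\K)\longrightarrow0\qquad(\lambda\to\infty).
\end{equation}
The following converse is the key to the article.

\begin{theorem}\label{th:real}
Let $g=(h,a)$ be a profile such that $\dist(g^\lambda,\K)\to0$ as $\lambda\to\infty$. There is a probability measure $\nu$ on $\Sigma$ such that, for $\nu$-almost every $x$,
$$
S_nf(x)=\int_0^na+o(n)\qquad\text{and}\qquad-\log\nu[x_{<n}]\ge\int_0^nh-o(n).
$$
\end{theorem}

We say that $\nu$ \emph{realizes} $g$. By dominated convergence, it then satisfies
\begin{equation}\label{eq:mean}
\int S_nf\,d\nu=\int_0^na+o(n),\qquad\Ent_\nu(x_{<n})\ge\int_0^nh-o(n).
\end{equation}

\subsection{Two operations on profiles}

\begin{lemma}\label{lem:harm}
Let $(g_N)$ be profiles with $\sup_N\dist(g_N^\lambda,\K)\to0$ as $\lambda\to\infty$. Every limit point of $\frac1{\ln N}\int_1^Ng_N(t)\frac{dt}t$ belongs to $\C$. In particular, for any measures $\nu_N$, so does every limit point of $\frac1{\ln N}\sum_{k<N}\frac{g_{\nu_N}(k)}{k+1}$.
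\end{lemma}

\begin{proof}
Let $\widetilde g_N=\frac1{\ln N}\int_1^Ng_N^\lambda\frac{d\lambda}\lambda$. Since $\dist(\cdot,\K)$ is convex, $\dist(\widetilde g_N,\K)\to0$. Also $\widetilde g_N(t)=\frac1{\ln N}\int_1^Ng_N(y)\frac{dy}y+O(|\ln t|/\ln N)$. This gives the first claim, and the second follows from \eqref{eq:near}.
\end{proof}

\begin{lemma}\label{lem:burst}
Let $g_0\in\K$, and let $\K(g_0)\subset\K$ be the closed convex hull of $\{g_0^\lambda:\lambda>0\}$. Let $(n_u)$ be increasing with $n_{u+1}/n_u\to\infty$. There is a profile $g$ such that $g^{n_u}\to g_0$, and $\dist(g^\lambda,\K(g_0))\to0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $(\chi_u)$ be the piecewise linear partition of unity on $\R$ with nodes $\ln n_u$, and set $g(t)=\sum_u\chi_u(\ln t)g_0(t/n_u)$. The slopes of the $\chi_u$ tend to $0$. Hence, for each $t>0$,
$$
g^\lambda(t)-\sum_u\chi_u(\ln\lambda)\,g_0^{\lambda/n_u}(t)\longrightarrow0\qquad(\lambda\to\infty).
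$$
Both claims follow by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{th:real}}\label{sec:real}

We cover the integers by small finite sets, called leaves, which are almost invariant under the dilations. On each leaf we copy the statistics of measures whose profiles approximate $g$. We then stack the leaves in random order, and read each letter on the top leaf.

\subsection{Leaves and their types}

After adding variables on which the $F_\delta$ do not depend, we may assume that $\ro_1=1$ and $\ro_2\ne1$. The multiplicative group generated by the $\ro_i$ is free abelian, with a basis $\beta_1,\dots,\beta_p>1$. List the numbers $\beta_1^{m_1}\cdots\beta_p^{m_p}$, $m_i\ge0$, as $\gamma_1,\gamma_2,\dots$, by non-decreasing order of $\max_im_i$. Set
$$
\Gamma_u=\{\gamma_1,\dots,\gamma_u\},\qquad G_u=\max\Gamma_u,\qquad\Gamma_u'=\{\gamma\in\Gamma_u:\ \ro_i\gamma\in\Gamma_u\text{ for all }i\}.
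$$
The set of exponent vectors of $\Gamma_u$ lies between two cubes $\{0,\dots,M-1\}^p$ and $\{0,\dots,M\}^p$. Therefore
\begin{equation}\label{eq:folner}
\gamma_u\ge1,\qquad\gamma_u\to\infty,\qquad\#\Gamma_u'/u\to1 .
\end{equation}

For an integer $j\ge1$, let
$$
Q(\gamma,j)=\Z\cap[\gamma j,\gamma(j+1)),\qquad L_{u,j}=\bigcup_{\gamma\in\Gamma_u}Q(\gamma,j).
$$
The set $L_{u,j}$ is a \emph{leaf of stage $u$}. We only consider $j$ so large, given $u$, that its blocks $Q(\gamma,j)$ are disjoint and ordered like the numbers $\gamma$. The \emph{$u$-type} of $j$ is the list of the integers
$$
\#Q(\gamma,j)\qquad\text{and}\qquad\big\lf\ro_i(\lceil\gamma j\rceil+m)\big\rf-\lceil\ro_i\gamma j\rceil,
$$
for $\gamma\in\Gamma_u$, $i\le\ell$ and $0\le m\le\#Q(\gamma,j)$.

\begin{lemma}\label{lem:type}
For each $u$ there are finitely many $u$-types, and the set of integers of a given $u$-type has a natural density.
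\end{lemma}

\begin{proof}
Let $\xi_\gamma=\lceil\gamma j\rceil-\gamma j\in[0,1)$. The integers in the list equal $\lceil\gamma-\xi_\gamma\rceil$ and $\lf\ro_i(\xi_\gamma+m)-\xi_{\ro_i\gamma}\rf$. So the type is a function of the vector $\xi=(\xi_\gamma)$, indexed by $\bigcup_i\ro_i\Gamma_u$. This function has finitely many level sets, each defined by finitely many affine inequalities.

As $j$ varies, $\xi$ is an orbit of a rotation, so it is equidistributed in a closed subgroup of a torus. In the unit cube this subgroup consists of finitely many pieces of affine subspaces. An affine hyperplane either contains such a piece or meets it in a relatively null set. Hence each level set is Jordan measurable in the subgroup, and the density exists.
\end{proof}

For $r\ge1$, let $\Delta_k^r=\{\lf\ro_ik\rf+m:\ i\le\ell,\ 0\le m<r\}$. This set contains $k$. Let $\omega(r)$ be the largest oscillation of a map $F_\delta$ when the first $r$ letters of each of its arguments are fixed, so that $\omega(r)\to0$. We say that $k\in Q(\gamma,j)$ is \emph{$r$-interior} to $L_{u,j}$ if $\gamma\in\Gamma_u'$ and $\lf\ro_ik\rf+m\in Q(\ro_i\gamma,j)$ for all $i\le\ell$ and $0\le m<r$.

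Suppose that $j$ and $j'$ have the same $u$-type. Then $\lceil\gamma j\rceil+m\mapsto\lceil\gamma j'\rceil+m$ defines an increasing bijection $k\mapsto k'$ from $L_{u,j}$ onto $L_{u,j'}$, with $\delta(k)=\delta(k')$. If $k$ is $r$-interior, this bijection sends $\lf\ro_ik\rf+m$ to $\lf\ro_ik'\rf+m$ for all $i\le\ell$ and $0\le m<r$.

\subsection{A law on each leaf}

A \emph{$u$-window of size $M$} is one of the $2^u$ half-open intervals of equal length into which $[2^M,2^{M+1})$ is divided, where $M\ge u$. Its length is denoted by $|W|$.

\begin{lemma}\label{lem:law}
For each $u$ there is $M_u$ with the following property. Let $W$ be a $u$-window of size $M\ge M_u$. For the integers $j\in W$, there are probability measures $\kappa_j$ on $\A^{L_{u,j}}$ and vectors $g_j(k)=(h_j(k),a_j(k))$, $k\in L_{u,j}$, with $0\le h_j(k)\le d$ and $|a_j(k)|\le\|f\|$, such that:
\begin{enumerate}
\item[(a)] for every $\gamma\in\Gamma_u$,
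$$\Big|\sum_{j\in W}\sum_{k\in Q(\gamma,j)}g_j(k)-\int_{\gamma W}g\Big|\le\frac{\gamma|W|}u;$$
\item[(b)] under $\kappa_j$, the entropy of the letter at $k$ given the letters at all smaller points of $L_{u,j}$ is at least $h_j(k)$;
\item[(c)] if $k$ is $r$-interior to $L_{u,j}$, and $X$ is a random sequence whose letters on $\Delta_k^r$ have the law induced by $\kappa_j$, then $|\E f_k(X)-a_j(k)|\le\omega(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $u$ and let $M\to\infty$. Write $W=2^M[t,t')$; there are finitely many possible pairs $(t,t')$. By the hypothesis on $g$ and the definition of $\K$, there is a finite convex combination such that
\begin{equation}\label{eq:model}
\dist\Big(g^{2^M},\ \sum_\iota c_\iota\,g_{\nu_\iota}^{\lambda_\iota}\Big)=o(1),\qquad\text{with all }\lambda_\iota\ge2^M .
\end{equation}
Draw $\iota$ with probability $c_\iota$. Given $\iota$, draw an integer $j'$ uniformly in $\lambda_\iota[t,t')$ and, independently, a sequence $x$ with law $\nu_\iota$.

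Let $j\in W$, and condition on the event that $j'$ has the same $u$-type as $j$. Let $\kappa_j$ be the conditional law of $(x_{k'})_{k\in L_{u,j}}$, and let $g_j(k)$ be the conditional expectation of $g_{\nu_\iota}(k')$. If the event has probability zero, let $\kappa_j$ be uniform and take for $g_j(k)$ the value at $k$ of the profile of the uniform measure. In that case (b) and (c) are clear.

Otherwise, (b) holds because the entropy can only decrease when one also conditions on $\iota$, on $j'$ and on all of $x_{<k'}$. For (c), couple $X$ and $x$ so that $T^{\lf\ro_ik\rf}X$ and $T^{\lf\ro_ik'\rf}x$ have the same first $r$ letters for each $i$. Since $\delta(k)=\delta(k')$, we get $|f_k(X)-f_{k'}(x)|\le\omega(r)$.

It remains to check (a). By Lemma~\ref{lem:type}, the law of the type of $j'$ differs by $o(1)$ from the law of the type of a uniform element of $W$. Hence
\begin{align*}
\frac1{|W|}\sum_{j\in W}\sum_{k\in Q(\gamma,j)}g_j(k)&=\E\sum_{k'\in Q(\gamma,j')}g_{\nu_\iota}(k')+o(1)\\
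&=\sum_\iota\frac{c_\iota}{t'-t}\int_{\gamma t}^{\gamma t'}g_{\nu_\iota}^{\lambda_\iota}+o(1)=\frac1{|W|}\int_{\gamma W}g+o(1),
\end{align*}
where the last step uses \eqref{eq:model}.
\end{proof}

\subsection{Stacking the leaves}

Choose powers of two $J_1<J_2<\cdots$ such that
$$
J_u\ge2^{M_u},\qquad J_u\ge e^{uG_u},\qquad J_{u+1}\ge(u+1)G_{u+1}J_u .
$$
For $J_u\le j<J_{u+1}$, put $L_j=L_{u,j}$, and let $\kappa_j$ and $g_j$ be given by Lemma~\ref{lem:law} for the $u$-window containing $j$. Then
\begin{equation}\label{eq:size}
\#L_j\le2uG_u\le2\ln j .
\end{equation}

Set $k_v=\gamma_vJ_v$, so that $k_{v+1}/k_v\ge v+1$. An integer $k$ lies in the block $Q(\gamma_v,j)$ only for $j=j_v(k):=\lf k/\gamma_v\rf$, and this block is part of $L_j$ if and only if $k\ge k_v$. So if $k_u\le k<k_{u+1}$, then $k$ lies in exactly $u(k):=u$ leaves, whose indices are $j_1(k),\dots,j_u(k)$. Their stages are at least $u-1$, because $k/\gamma_v\ge J_u/G_u\ge J_{u-1}$ for $v\le u$. Define
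$$
\bar g(k)=(\bar h(k),\bar a(k))=\frac1{u(k)}\sum_{v\le u(k)}g_{j_v(k)}(k)\quad(k\ge k_1),\qquad\bar g(k)=0\quad(k<k_1).
$$
We claim that
\begin{equation}\label{eq:gbar}
\sum_{k<n}\bar g(k)=\int_0^ng+o(n).
\end{equation}
Let $k_u\le n\le k_{u+1}$ and $v\le u$. Apart from two end pieces of length at most $2^{1-u}n$, the interval $[k_u,n)$ is a disjoint union of sets $\gamma_vW$, where the $W$ are windows of stage at least $\max(v,u-1)$. By (a), and after averaging over $v$,
$$
\sum_{k_u\le k<n}\bar g(k)-\int_{k_u}^ng=O(n/u).
$$
Since $(k_u)$ grows at least geometrically, summing these estimates gives \eqref{eq:gbar}.

Now take independent random variables $\zeta_j$, uniform on $[0,1]$, and $Y^j$, with law $\kappa_j$, for $j\ge J_1$. For $k\ge k_1$, let $j(k)$ be the index $j$ with the largest $\zeta_j$ among those such that $k\in L_j$. Set
$$
X_k=Y_k^{j(k)}.
$$
For $k<k_1$, let $X_k$ be a fixed letter. Let $\nu_\zeta$ be the law of $X$ given $\zeta=(\zeta_j)$. We show that $\nu_\zeta$ realizes $g$ for almost every $\zeta$. By Fubini's theorem, it suffices to prove that the two required estimates hold almost surely for $x=X$.

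\subsection{The sums $S_nf(X)$}

Fix $r$ and set $r'=(r+1)/\min_i\ro_i$. Let $k$ be large and $u=u(k)$. Call $v\le u$ \emph{good} for $k$ if $\gamma_v\in\Gamma'_{u-1}$ and $k$ is at distance at least $r'$ from $\gamma_v\Z$. In that case $k$ is $r$-interior to $L_{j_v(k)}$, and this leaf contains $\Delta_k^r$.

Let $N_k$ be the number of good $v$. At most $(2r'+1)(n/\gamma_v+2)$ integers $k<n$ are within distance $r'$ of $\gamma_v\Z$. By \eqref{eq:folner}, it follows that $\sum_{k_u\le k<n}(1-N_k/u)\le\ep_un$ for $k_u\le n\le k_{u+1}$, where $\ep_u\to0$. Hence
\begin{equation}\label{eq:good}
\sum_{k_1\le k<n}\Big(1-\frac{N_k}{u(k)}\Big)=o(n).
\end{equation}

Let $T_k\ge u$ be the number of leaves which meet $\Delta_k^r$. Since $k_{v+1}/k_v\to\infty$, each point of $\Delta_k^r$ lies in at most $u+1$ leaves when $k$ is large. The $N_k$ good leaves are among them, so
$$
T_k-N_k\le\ell r\,(u+1-N_k).
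$$
Each good leaf has the largest $\zeta_j$ among these $T_k$ leaves with probability $1/T_k$. On that event, $X$ coincides with $Y^j$ on $\Delta_k^r$. Thus (c) gives
$$
|\E f_k(X)-\bar a(k)|\le\omega(r)+2\|f\|\Big(1-\frac{N_k}{T_k}\Big)\le\omega(r)+2\|f\|\,\ell r\,\frac{u+1-N_k}u .
$$
Sum over $k<n$, use \eqref{eq:gbar} and \eqref{eq:good}, and let $r\to\infty$. We obtain $\E S_nf(X)=\int_0^na+o(n)$.

To pass to an almost sure statement we use McDiarmid's inequality \cite{McD}. If a real function of $m$ independent variables changes by at most $c$ when one variable is changed, then it deviates from its mean by more than $y$ with probability at most $2\exp(-2y^2/(mc^2))$.

Up to an error $\omega(r)n$ in $S_nf$, we may replace each $f_k$ by a function of the letters in $\Delta_k^r$. Then $S_nf(X)$ depends on $O(n)$ of the pairs $(\zeta_j,Y^j)$. Changing one pair changes $X$ only on $L_j$, so by \eqref{eq:size} it changes the sum by $O(\ln n)$. By the Borel--Cantelli lemma, and since $r$ is arbitrary, almost surely $S_nf(X)=\int_0^na+o(n)$.

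\subsection{The mass of the cylinders}

The variable $j(k)$ is uniform on $\{j_1(k),\dots,j_{u(k)}(k)\}$, so $\E\,h_{j(k)}(k)=\bar h(k)$. Changing $\zeta_j$ affects $j(k)$ only for $k\in L_j$. McDiarmid's inequality and \eqref{eq:gbar} therefore give, almost surely,
\begin{equation}\label{eq:h}
\sum_{k_1\le k<n}h_{j(k)}(k)=\int_0^nh+o(n).
\end{equation}

Fix $\zeta$ for which \eqref{eq:h} holds. The measure $\nu_\zeta$ is the product, over $j$, of the marginals of $\kappa_j$ on the sets $\{k:j(k)=j\}$. Hence $-\log\nu_\zeta[X_{<n}]$ is a sum of at most $n$ independent terms. Each term is the information of a word of at most $2\ln n$ letters, so it has variance $O(\ln^2n)$.

The mean of the sum is $\sum_{k<n}\Ent_{\nu_\zeta}(x_k|x_{<k})$. In the $k$-th term of this mean, the letter $Y_k^{j(k)}$ is conditioned on only some of the earlier letters of its leaf. By (b), the mean is thus at least the left side of \eqref{eq:h}.

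Chebyshev's inequality and the Borel--Cantelli lemma now give $-\log\nu_\zeta[X_{<n}]\ge\int_0^nh-o(n)$ almost surely, along the squares $n=m^2$. The left side is non-decreasing in $n$ and $h$ is bounded, so the estimate holds for all $n$. This proves Theorem~\ref{th:real}. \qed

\section{Proofs of the main results}\label{sec:proofs}

We use the following standard facts. If a Borel set $E\subset\Sigma$ has dimension larger than $s>0$, it carries a probability measure with $\nu[x_{<n}]\le C2^{-sn}$. For $s=0$, a Dirac mass does the same on any non-empty set. We call such a $\nu$ an $s$-Frostman measure; it satisfies $\Ent_\nu(x_{<n})\ge sn-O(1)$. Conversely, if $E$ carries a measure whose lower (respectively upper) local dimension is at least $s$ almost everywhere, then $\dim E\ge s$ (respectively $\dim_PE\ge s$) \cite{Falconer}.

We also use the minimax theorem \cite{Sion}. If $Y$ is convex and $\mathcal L(g,y)$ is affine in each variable and continuous in $g\in\K$, then $\max_\K\inf_Y\mathcal L=\inf_Y\max_\K\mathcal L$.

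\subsection{Proof of Theorem~\ref{th:limit}}

Item (1) is contained in the next statement.

\begin{proposition}\label{prop:free}
The limits defining $P$ and $\Psi_f$ exist, and
$$
P(\langle q,f\rangle)=\max_{(h,\alpha)\in\C}\big(h+\langle q,\alpha\rangle\big),\qquad
\Psi_f(v,w)=\max_{(h,a)\in\K}\int_0^\infty\big(wh+\langle v,a\rangle\big).
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:var}, the $N$-th term in the definition of $P(\langle q,f\rangle)$ is
$$
\max_\nu\frac1{\ln N}\sum_{k<N}\frac{\langle(1,q),g_\nu(k)\rangle}{k+1}.
$$
Lemma~\ref{lem:harm} bounds its upper limit by the announced maximum. For the lower limit, take $\nu$ realizing a constant profile $(h,\alpha)\in\C$, and use \eqref{eq:mean} and \eqref{eq:abel}.

Similarly, the $n$-th term in the definition of $\Psi_f(v,w)$ is $\max_\nu\int\langle(w,v),g_\nu^n\rangle+O(1/n)$. Its upper limit is bounded by \eqref{eq:near}. For the lower limit, let $g_0\in\K$ be a maximizer. Any sequence of integers tending to infinity has a subsequence $(n_u)$ as in Lemma~\ref{lem:burst}. Let $\nu$ realize the profile given by that lemma. The function $w$ is a positive combination of indicators $\one_{[0,t)}$, and $v$ is a linear combination of them. So \eqref{eq:mean} gives $\liminf_u\int\langle(w,v),g_\nu^{n_u}\rangle\ge\int\langle(w,v),g_0\rangle$.
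\end{proof}

\subsubsection*{The Hausdorff dimension}
Let $\Phi_f(\alpha)=\max\{h:(h,\alpha)\in\C\}$, with $\max\emptyset=-\infty$. This function is concave and upper semi-continuous. By Proposition~\ref{prop:free} and Legendre duality, it is the right side of (2).

If $\Phi_f(\alpha)\ge0$, a measure realizing the constant profile $(\Phi_f(\alpha),\alpha)$ is carried by $E_f(\alpha)$, and its lower local dimension is at least $\Phi_f(\alpha)$. Hence $\dim E_f(\alpha)\ge\Phi_f(\alpha)$.

Conversely, let $\nu$ be an $s$-Frostman measure on $E_f(\alpha)$. Then $\int S_nf\,d\nu=n\alpha+o(n)$. By \eqref{eq:abel} and Lemma~\ref{lem:harm}, $\C$ contains a point $(h,\alpha)$ with $h\ge s$. This proves (2).

\subsubsection*{The packing dimension}
Let $\Pi(\alpha)=\max\{\int_0^1h:\ (h,a)\in\K,\ a\equiv\alpha\}$. Apply the minimax theorem to $\int_0^1h+\int\langle v,a-\alpha\rangle$, with $v\in\mathcal V$. With Proposition~\ref{prop:free}, it shows that $\Pi(\alpha)$ is the right side of (3).

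Let $g_0$ be a maximizer. Every element of $\K(g_0)$ has second component $\alpha$. So a measure realizing the profile of Lemma~\ref{lem:burst} is carried by $E_f(\alpha)$, and its upper local dimension is at least $\Pi(\alpha)$. Hence $\dim_PE_f(\alpha)\ge\Pi(\alpha)$.

Conversely, for each $\ep>0$, the set $E_f(\alpha)$ is covered by the countably many sets
$$
E_{m,\ep}=\{x:\ |S_nf(x)-n\alpha|\le\ep n\text{ for all }n\ge m\}.
$$
If $E_{m,\ep}$ is not empty, pick one of its points in each cylinder of length $n$ that it meets, and let $\nu_n$ be uniform on these points. A suitable limit point $(h,a)\in\K$ of $(g_{\nu_n}^n)$ has $\int_0^1h$ equal to the upper box dimension of $E_{m,\ep}$. It also satisfies $|\int_0^t(a-\alpha)|\le\ep t$ for all $t$. So $\dim_PE_f(\alpha)$ is at most the maximum of $\int_0^1h$ under this constraint. Letting $\ep\to0$ and using the compactness of $\K$, we get (3). \qed

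\begin{remark}\label{rem:conformal}
Let $\chi>0$ be H\"older, and suppose that $[x_{<n}]$ has diameter comparable to $2^{-\sum_{k<n}\chi(T^kx)}$, as on a cookie-cutter set. The dimension of $E_f(\alpha)$ then becomes $\max_{c>0}\Phi_{(f,\chi)}(\alpha,c)/c$, where $(f,\chi)$ is the interaction $(f_k,\chi\circ T^k)$. Indeed, a measure realizing the constant profile $(h,\alpha,c)$ has lower local dimension at least $h/c$. Conversely, an $s$-Frostman measure for this metric satisfies $\Ent_\nu(x_{<n})\ge s\int\sum_{k<n}\chi\circ T^k\,d\nu-O(1)$, so Lemma~\ref{lem:harm} gives a point $(h,\alpha,c)\in\C$ with $h\ge sc$.
\end{remark}

\subsection{Proof of Theorem~\ref{th:ldp}}

We work with the interaction $(f_k,\varphi\circ T^k)$, and write its profiles as $(h,a,b)$. Fix an integer $R\ge\max(1,\ro_1,\dots,\ro_\ell)$. By uniform continuity, the oscillation of $S_nf$ on cylinders of length $Rn$ is $o(n)$. Define
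$$
\mathcal I(\alpha)=-\max\Big\{\int_0^R(h+b):\ (h,a,b)\in\K,\ \int_0^1a=\alpha\Big\}.
$$
This function is convex, lower semi-continuous, and infinite outside a compact set.

\subsubsection*{Upper bound}
Let $B$ be a closed ball. Let $A_n$ be the union of the cylinders of length $Rn$ which meet $\{S_nf/n\in B\}$. When $A_n$ is not empty, set $\nu_n=\mathsf m(\cdot\,|A_n)$. Then
$$
\log\mathsf m(A_n)=\Ent_{\nu_n}(x_{<Rn})+\int\sum_{k<Rn}\varphi\circ T^k\,d\nu_n+o(n),
$$
and $\frac1n\int S_nf\,d\nu_n$ is within $o(1)$ of $B$. Passing to limit points of $g_{\nu_n}^n$ gives $\limsup\frac1n\log\mathsf m(A_n)\le-\inf_B\mathcal I$. Since $S_nf/n$ is bounded, the upper bound for closed sets follows by covering with finitely many small balls.

\subsubsection*{Lower bound}
Let $g_0=(h,a,b)$ attain the maximum defining $\mathcal I(\alpha)$, and let $\ep>0$. Let $(n_u)$ be as in Lemma~\ref{lem:burst}, and let $\nu$ realize the profile given there. For $n=n_u$ large, the points $x$ such that
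$$
|S_nf(x)-n\alpha|\le\ep n,\qquad\sum_{k<Rn}\varphi(T^kx)\ge n\int_0^Rb-\ep n,\qquad-\log\nu[x_{<Rn}]\ge n\int_0^Rh-\ep n
$$
have $\nu$-measure at least $1/2$. So they meet at least $\frac12\,2^{n\int_0^Rh-\ep n}$ cylinders of length $Rn$. Adding the $\mathsf m$-measures of these cylinders, we get
$$
\mathsf m(|S_nf-n\alpha|\le2\ep n)\ge2^{-n(\mathcal I(\alpha)+3\ep)} .
$$
Every sequence of integers tending to infinity has such a subsequence $(n_u)$, so the bound holds for all large $n$. \qed

\subsection{Upper bound for the singularity spectrum: proof of Proposition~\ref{prop:upper}}

By Lemma~\ref{lem:var} and \eqref{eq:abel},
\begin{equation}\label{eq:flat}
\log\Big\|2^{-q\sum_{n\le N}U_n/n^2}\Big\|_{\mathbf h_N}=\max_\nu\sum_{n\le N}\frac1{n^2}\Big(\Ent_\nu(x_{<n})-q\int U_n\,d\nu\Big)+O(1).
\end{equation}
Maximizing each term separately, with Lemma~\ref{lem:var} again, gives $\tau_U^\flat\ge\tau_U$. Since $\one_{[0,1)}\in\W$, it follows that $\Lambda_U\le\tau_U^*$.

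Now let $\nu$ be an $s$-Frostman measure on $\underline E_U(H)$. Fatou's lemma gives $\int U_n\,d\nu\ge nH-o(n)$. So for $q\le0$, \eqref{eq:flat} yields $-\tau_U^\flat(q)\ge s-qH$. Hence $s\le\Lambda_U^-(H)$.

Next let $q\ge0$, $w\in\W$ and $\ep>0$. By the Borel--Cantelli lemma, the set $\{U_n\le n(H+\ep)\}$ has $\nu$-measure at least $n^{-2}$ for infinitely many $n$. For these $n$, let $\nu_n$ be $\nu$ conditioned on this set. Then $\Ent_{\nu_n}(x_{<m})\ge sm-O(\log n)$ for all $m$. Since $w$ is a convex combination of functions $t^{-1}\one_{[0,t)}$,
$$
\sum_kw(k/n)\,\Ent_{\nu_n}(x_k|x_{<k})\ge sn-o(n).
$$
By Lemma~\ref{lem:var}, $-\tau_U(q,w)\ge s-q(H+\ep)$. Hence $s\le\Lambda_U^+(H)$. \qed

\subsection{Lower bound for the singularity spectrum: proof of Theorem~\ref{th:sing}}

We may assume $U_n=S_n\psi$, and we use the sets $\K$ and $\C$ attached to $\psi$. By Proposition~\ref{prop:free} and \eqref{eq:abel}, the lower limits are limits, and
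$$
\tau_U(q,w)=-\Psi_\psi(-q\one_{[0,1)},w),\qquad\tau_U^\flat(q)=-P(-q\psi).
$$
In view of Proposition~\ref{prop:upper}, it remains to identify $H_0$ and to prove two lower bounds.

\subsubsection*{The top of the spectrum}
Let $\mathsf u$ be the uniform measure. Limit points of $g_{\mathsf u}^n$ show that $\K$ contains profiles with $h\equiv d$. Let $(d,a)$ be any of them. The lower bound in the proof of Theorem~\ref{th:ldp}, with $\mathsf m=\mathsf u$ and $\varphi=-d$, shows that for each $\ep>0$
$$
\mathsf u\Big(\Big|\frac{S_n\psi}n-\int_0^1a\Big|\le\ep\Big)\ge2^{-o(n)}.
$$
On the other hand, apply McDiarmid's inequality to a locally constant approximation of $\psi$. It shows that $S_n\psi/n$ deviates from its mean by more than $\ep$ with exponentially small probability. So this mean converges, and its limit is $H_0=\int_0^1a$. The same applies to the dilates of $(d,a)$. Therefore \emph{the constant $(d,H_0)$ is the only element of $\K$ with $h\equiv d$.}

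\subsubsection*{Decreasing part: $H\ge H_0$}
For $q>0$ we have $qH-\tau_U^\flat(q)\ge qH+d-qH_0\ge d=-\tau_U^\flat(0)$. So positive $q$ play no role in the infimum of Theorem~\ref{th:limit}(2), and
$$
\dim\underline E_U(H)\ge\dim E_\psi(H)=\inf_{q\in\R}\big(qH-\tau_U^\flat(q)\big)=\Lambda_U^-(H).
$$

\subsubsection*{Increasing part: $H\le H_0$}
For $g=(h,a)$, set $\underline h(g)=\inf_{t>0}\frac1t\int_0^th=\inf_{w\in\W}\int wh$. This function is concave, upper semi-continuous and invariant under $g\mapsto g^\lambda$. Let
$$
\Theta(H)=\max\Big\{\underline h(g):\ g=(h,a)\in\K,\ \int_0^1a\le H\Big\}.
$$
By the minimax theorem and Proposition~\ref{prop:free},
$$
\Theta(H)=\max_{\K}\inf_{q\ge0,\,w\in\W}\Big(\int wh+q\Big(H-\int_0^1a\Big)\Big)=\Lambda_U^+(H).
$$
The function $\Theta$ is concave. By the first step, $\Theta(H_0)=d$ and $\Theta(H')<d$ for $H'<H_0$. Hence $\Theta$ is strictly increasing on the part of $(-\infty,H_0]$ where it is finite.

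Suppose $\Theta(H)>-\infty$, since otherwise there is nothing to prove, and let $g_0=(h_0,a_0)$ be a maximizer. All dilates of $g_0$ have the same value of $\underline h$. By strict monotonicity, none of them has $\int_0^1a<H$. So $\int_0^1a_0=H$, and every $(h,a)\in\K(g_0)$ satisfies
$$
\int_0^1h\ge\Theta(H),\qquad\int_0^1a\ge H .
$$
The profile $g=(h,a)$ of Lemma~\ref{lem:burst} therefore satisfies
$$
\liminf_n\frac1n\int_0^nh\ge\Theta(H),\qquad\liminf_n\frac1n\int_0^na=H .
$$
A measure realizing $g$ is carried by $\underline E_U(H)$, and its lower local dimension is at least $\Theta(H)$. Thus $\dim\underline E_U(H)\ge\Lambda_U^+(H)$. \qed

\subsection{Proof of Theorem~\ref{th:toom}}

We need Toom's stability theorem for the north-east-center majority rule \cite{Toom}, in the following form. Let $e_1,e_2,e_3$ be the canonical basis of $\Z^3$.

\emph{There is $\ep_0\in(0,1/2)$ with the following property. Let $Z\subset\Z^3$ be finite, and declare its points faulty independently with probability $\ep\le\ep_0$. Put $y_z=+$ outside $Z$, $y_z=-$ at the faulty points, and $y_z=\maj(y_{z+e_1},y_{z+e_2},y_{z+e_3})$ at the other points of $Z$. Then $y_0=-$ with probability at most $1/9$.}

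This is the usual statement with $-(z_1+z_2+z_3)$ as time. Forcing the value $+$ outside $Z$ can only help, since the rule is monotone.

Fix $\ep\le\ep_0$. Let $\nu_n^+$ be the law of the sequence with $x_k=+$ for $k<n^{2/3}$, whose later letters are drawn successively according to $\mathsf p(\cdot\,|\maj(x_{\lf k/2\rf},x_{\lf k/3\rf},x_{\lf k/5\rf}))$. We can generate it from independent uniform variables $\zeta_k$, in such a way that $x_k$ equals the majority whenever $\zeta_k\ge\ep$.

Let $k\le n^{4/3}$. For $z\in\Z_{\ge0}^3$, set $k(z)=\lf k/(2^{z_1}3^{z_2}5^{z_3})\rf$, and let $Z=\{z:k(z)\ge n^{2/3}\}$. The map $z\mapsto k(z)$ is injective on $Z$. Indeed, if $m<m'$ are positive integers with $k/m'\ge n^{2/3}$, then
$$
\frac km-\frac k{m'}\ge\frac{(k/m')^2}k\ge1 .
$$
Declare $z\in Z$ faulty when $\zeta_{k(z)}<\ep$; these events are independent. The indices $\lf k(z)/2\rf$, $\lf k(z)/3\rf$, $\lf k(z)/5\rf$ are the numbers $k(z+e_i)$. By induction and monotonicity, $y_z=+$ implies $x_{k(z)}=+$. So $\nu_n^+(x_k=-)\le1/9$.

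It follows that for $n^{2/3}\le k\le n^{4/3}$, the majority governing $x_k$ equals $+$ with probability $\theta_k\ge2/3$. Let $\eta_+>\eta_-$ be the entropies of $\mathsf p(\cdot|+)$ and $\mathsf p(\cdot|-)$. For these $k$,
$$
\Ent_{\nu_n^+}(x_k|x_{<k})=\int\psi_k\,d\nu_n^+=\theta_k\eta_++(1-\theta_k)\eta_- .
$$
So every limit point of $g_{\nu_n^+}^n$ satisfies $h=a\ge(2\eta_++\eta_-)/3$ almost everywhere. By Lemma~\ref{lem:harm}, $\C$ contains a point $(H_2,H_2)$ with $H_2\ge(2\eta_++\eta_-)/3$. Starting from the letter $-$ instead, we find $(H_1,H_1)\in\C$ with $H_1\le(\eta_++2\eta_-)/3<H_2$.

Since $\mathsf p$ is a transition matrix, the sum of $2^{-S_n\psi}$ over the words of length $n$ does not depend on $n\ge1$. Thus $\tau_U(1)=0$. By convexity of $\C$, Theorem~\ref{th:limit} and Proposition~\ref{prop:upper}, every $H\in[H_1,H_2]$ satisfies
$$
H\le\dim E_\psi(H)\le\dim\underline E_U(H)\le\tau_U^*(H)\le H .
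$$
Finally, Propositions~\ref{prop:upper} and~\ref{prop:free} give
$$
\tau_U(q)\le\tau_U^\flat(q)\le\min\big((q-1)H_1,(q-1)H_2\big),
$$
with equalities at $q=1$. Both functions therefore have a corner at $q=1$. \qed

\end{document}
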